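# Homogenization of fully coupled fast–slow systems with intermittent fast dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove convergence to a diffusion for deterministic fast–slow systems in which the fast map is nonuniformly expanding and depends on the slow variable. For intermittent maps the result covers the whole diffusive range $\gamma<1/2$, and the drift contains an explicit linear response term. We also find the order of the weak error, exactly for $\gamma<1/3$ and up to logarithms otherwise.

## 1. Introduction

Consider the system
$$
x_{k+1}=x_k+\varepsilon b(x_k,y_k)+\varepsilon^2a(x_k,y_k),\qquad y_{k+1}=T_{x_k}y_k,\qquad x_0=\xi\in\mathbb R^d, \tag{1}
$$
in which only $y_0$ is random. The homogenization problem is to show that $x^\varepsilon(t)=x_{\lfloor t/\varepsilon^2\rfloor}$ converges to a diffusion. The system is a *skew product* if $T_x$ does not depend on $x$, and *fully coupled* otherwise.

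### Previous results

For skew products the theory was developed by Melbourne–Stuart [18] and Kelly–Melbourne [13]. Korepanov–Kosloff–Melbourne [15] and Chevyrev–Friz–Korepanov–Melbourne–Zhang [4] proved homogenization for nonuniformly expanding maps under optimal moment assumptions. Fleming-Vázquez [10] extended this to nonuniformly hyperbolic maps. These works treat the fast orbit as a given driving signal, so the fast map cannot depend on $x$. For scalar skew products, rates in path-space metrics, with exponent at most $1/3$ in $\varepsilon$, are due to Antoniou–Melbourne [1] and Liu–Wang [16].

For fully coupled systems, diffusion approximations are known when the fast motion has uniform hyperbolicity. See Dolgopyat [7], Chernov–Dolgopyat [3], Dolgopyat–Liverani [8] and De Simoi–Liverani [5, 6]. Engel–Gkogkas–Kuehn [9] give conditional results for coupled flows, under stochastic stability and growth assumptions. The introduction of [14] records the nonuniformly hyperbolic case as open even for averaging. I know of no previous homogenization theorem for a fully coupled system with intermittent fast dynamics.

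### Main result

Let $T_x$ be the Liverani–Saussol–Vaienti map [17] with parameter $\gamma(x)$:
$$
T_xy=\begin{cases}y\,(1+(2y)^{\gamma(x)}),&0\le y\le \frac12,\\ 2y-1,&\frac12<y\le1.\end{cases}
$$
Let $\mu_x$ be its absolutely continuous invariant probability measure. Greek indices denote coordinates in $\mathbb R^d$ and are summed when repeated.

**Theorem 1.** *Let $\gamma:\mathbb R^d\to[\gamma_-,\gamma_+]\subset(0,\frac12)$ and $a,b:\mathbb R^d\times[0,1]\to\mathbb R^d$ be smooth and bounded with all derivatives. Assume $\int b(x,y)\,d\mu_x(y)=0$ for all $x$. Let $y_0$ have any probability density $\rho_0$.*

*(a) The Abel sum*
$$
Q^{\alpha\beta}(x,x')=\lim_{r\uparrow1}\sum_{n\ge0}r^n\int b^\alpha(x,y)\,b^\beta(x',T_{x'}^nT_xy)\,d\mu_x(y)
$$
*exists and is differentiable in $x'$. The process $x^\varepsilon$ converges in law in $D([0,1],\mathbb R^d)$ to the solution of*
$$
dX=\bar a(X)\,dt+\Sigma(X)^{1/2}dW,\qquad X(0)=\xi, \tag{2}
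$$
*where*
$$
\bar a^\beta(x)=\int a^\beta d\mu_x+\frac{\partial Q^{\alpha\beta}}{\partial x'^\alpha}(x,x),\qquad
\Sigma(x)=\int b\otimes b\,d\mu_x+Q(x,x)+Q(x,x)^{\mathsf T}. \tag{3}
$$

*(b) If $\rho_0$ is smooth and positive on $[0,1]$, then the weak error*
$$
\mathcal E(\varepsilon)=\sup_{t\le1}\ \sup_{\|f\|_{C^4}\le1}\big|\mathbb Ef(x^\varepsilon(t))-\mathbb Ef(X(t))\big|
$$
*is $O(\varepsilon)$ if $\gamma_+<\frac13$, and $O(\varepsilon^{1/\gamma_+-2}|\log\varepsilon|^{41})$ if $\frac13\le\gamma_+<\frac12$.*

*(c) For each constant $\gamma\in(0,\frac12)$ there are examples with $\mathcal E(\varepsilon)\ge c\varepsilon$, and examples with $\mathcal E(\varepsilon)\ge c\,\varepsilon^{1/\gamma-2}|\log\varepsilon|^{-1/\gamma}$, for all small $\varepsilon$.*

The range of $\gamma$ is optimal, since the central limit theorem with this scaling fails for $\gamma\ge\frac12$ [11]. The coupling need not be small, and $\Sigma$ may be degenerate. The derivative in (3) acts on $T_{x'}$ as well as on $b$; the first contribution is absent for skew products. To my knowledge, (b) is new even for general skew products.

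Theorem 1 is deduced from a general result, Theorem 2, which allows fast variables of any dimension.

### Method

As in [15], one solves the cohomological equation on the *induced* map, uniformly over the family, where the solution is bounded. Long excursions then enter only through martingale increments, whose conditional moments are bounded by moments of the return time [15, §2.1]. A second decomposition treats the quadratic terms. This is why two moments suffice.

The martingales in [15] are stationary and run backwards, and we have no invariant measure for (1) to work with. We use an adjoint decomposition, in which coboundaries are linear functionals of the conditional density. These functionals can be differentiated in $x$.

We combine this with Dolgopyat's standard pairs [7, 5] and with perturbed test functions [19]. Differentiating resolvents with loss of regularity is a familiar device from [12]. Linear response for the uncoupled intermittent maps is due to Baladi–Todd, Korepanov and Bahsoun–Saussol [2].

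We use the following standard facts. Suppose $\bar a,\Sigma\in C_b^6$ and $\Sigma\ge0$, and put $\mathcal A=\bar a\cdot\nabla+\frac12\Sigma:\nabla^2$. Then $\Sigma^{1/2}$ is Lipschitz and the martingale problem for $\mathcal A$ is well posed [20, Chapters 5–6]. For $f\in C_b^\infty$, the function $u(t,x)=\mathbb E_xf(X(t))$ satisfies
$$
\partial_tu=\mathcal Au,\qquad \sup_{t\le1}\|u(t)\|_{C^4}\le C\|f\|_{C^4}. \tag{4}
$$
This is Oleinik's estimate [20, §3.2], which requires no ellipticity.

## 2. A general theorem

Let the fast phase space contain $Y=[0,1]^m$, and let $a,b$ be bounded. Write $\mathcal T_\varepsilon$ for the map defined by (1).

We are given a countable set $I$, integers $\tau_i\ge1$, numbers $\sigma_i\ge\tau_i$ and $w_i>0$, and constants $\lambda<1$ and $\delta_0>0$. For $0\le\varepsilon\le\delta_0/\sigma_i$, $x\in\mathbb R^d$ and $z\in Y$ we are given smooth maps
$$
\psi_i(\varepsilon,x,z)\in Y,\qquad B_i(\varepsilon,x,z)\in\mathbb R^d,\qquad\text{with } J_i=|\det D_z\psi_i|>0 .
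$$
They describe an excursion of type $i$ by its initial slow value $x$ and its final fast value $z$. In the hypotheses, $D$ denotes differentiation in $(x,z)$.

**(H1) Excursions.** For $z\in\operatorname{int}Y$,
$$\mathcal T_\varepsilon^{\tau_i}\big(x,\psi_i(\varepsilon,x,z)\big)=\big(x+\varepsilon B_i(\varepsilon,x,z),\,z\big).$$
For fixed $(\varepsilon,x)$, the map $(i,z)\mapsto\psi_i(\varepsilon,x,z)$, with $z\in\operatorname{int}Y$, is injective.

**(H2) Regularity.** We have $|D_z\psi_i|\le\lambda$. For $1\le k\le10$,
$$|D_z^kB_i|+|D_z^k\log J_i|\le C,\qquad |D^k\log J_i|\le C\sigma_i .$$
For $k,l\ge0$ with $k+l\le10$,
$$
|D^k\partial_\varepsilon^l\psi_i|\le C\sigma_i^l,\qquad |D^k\partial_\varepsilon^lB_i|\le C\sigma_i^{l+1},\qquad |D^k\partial_\varepsilon^lJ_i|\le Cw_i\sigma_i^l .
$$

**(H3) Tails.** If $s\ge1$, $\varepsilon s\le\delta_0$, and $G:Y\to\mathbb R^d$ satisfies $|DG|\le\delta_0$, then
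$$
\operatorname{Leb}\Big\{y\in Y:\ y\notin\bigcup_{\sigma_i\le s}\psi_i(\varepsilon,G(y),Y)\Big\}\le C\sum_{\sigma_i>s}w_i .
$$

**(H4) Second moment.** $\sum_i w_i\sigma_i^2<\infty$.

At $\varepsilon=0$, (H1) and (H3) show that the $\psi_i$ are the inverse branches of an expanding map $F_x$, defined almost everywhere on $Y$. Let $h=h_x$ be its invariant density (see Lemma 3). Define $B$ and $\tau$ on $Y$ by $B\circ\psi_i=B_i$ and $\tau\circ\psi_i=\tau_i$, at $\varepsilon=0$.

**(H5) Centering.** $\int_YBh=0$ for every $x$.

Put
$$\kappa=\kappa(\varepsilon)=\sum_iw_i\sigma_i^2\min(1,\varepsilon\sigma_i).$$
Then $\kappa\to0$ as $\varepsilon\to0$, and $\kappa\ge c\varepsilon$.

**Theorem 2.** *Assume (H1)–(H5), and let $y_0$ have a density $\rho_0$ on $Y$. Then $x^\varepsilon$ converges in law to the solution of (2), with coefficients given by (8) and (9) below. If $\rho_0$ is smooth and positive on $Y$, then $\mathcal E(\varepsilon)=O(\kappa(\varepsilon))$.*

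## 3. The frozen maps and the correctors

Write $\|\cdot\|_k$ for the $C^k(Y)$ norm and $\partial_\alpha=\partial/\partial x^\alpha$. Let $P_i\rho=(\rho\circ\psi_i)J_i$. By (H2),
$$
\|\partial_x^j\partial_\varepsilon^lP_i\rho\|_k\le Cw_i\sigma_i^l\|\rho\|_{k+j+l},\qquad k+j+l\le10. \tag{5}
$$
From now on $\psi_i,B_i,P_i$ without arguments are evaluated at $\varepsilon=0$, and a dot denotes $\partial_\varepsilon|_{\varepsilon=0}$. The transfer operator of $F_x$ is $P=\sum_iP_i$.

**Lemma 3.** *The operator $P$ has a positive invariant probability density $h$. This density and the operator $R\rho=\sum_{n\ge0}P^n(\rho-h\int\rho)$ satisfy, uniformly in $x$,*
$$
\|\partial_x^jh\|_k\le C,\qquad \|\partial_x^jR\rho\|_k\le C\|\rho\|_{k+j}\qquad(k\ge1,\ k+j\le10).
$$

*Proof.* Let $\mathcal C$ be the set of positive $C^1$ probability densities with $|D\rho|\le K\rho$. For large $K$ and $\rho\in\mathcal C$,
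$$|DP\rho|\le(\lambda K+C)P\rho\le(K-1)P\rho .$$
Hence $(P\rho-c)/(1-c)\in\mathcal C$ for $c=K^{-1}e^{-K\sqrt m}$. Iterating gives $\|P^n(\rho-\tilde\rho)\|_1\le C(1-c)^n$ for $\rho,\tilde\rho\in\mathcal C$. This yields $h$ and the bound $P^n1\le C$. It also yields exponential decay of $P^n$ on mean-zero $C^1$ functions $\rho$, since $1+\rho\in\mathcal C$ when $\|\rho\|_1$ is small.

For $2\le k\le10$ we have the pointwise bound
$$|D^kP\rho|\le\lambda P|D^k\rho|+C\|\rho\|_{k-1}.$$
Iterate this and use $P^n1\le C$. By induction on $k$, we get uniform exponential decay on mean-zero $C^k$ functions.

On mean-zero functions,
$$R_{x'}-R_x=R_{x'}(P_{x'}-P_x)R_x .$$
By (5), $P_x$ is strongly continuous on $C^k$ and strongly differentiable from $C^{k+1}$ to $C^k$. So the same holds for $R_x$, with $\partial_\alpha R=R(\partial_\alpha P)R$. Each further derivative in $x$ costs one derivative of $\rho$. The identity $h=1+R(P1-1)$ now gives the bounds for $h$, and hence those for $R$ on all functions. ∎

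Define the following linear functionals, which depend on $x$:
$$
\mathsf b(\rho)=\sum_i\int B_iP_i\rho,\qquad \mathsf t(\rho)=\sum_i\tau_i\int P_i\rho,\qquad \Lambda=\mathsf b\circ R .
$$
Put $\bar\tau=\mathsf t(h)\ge1$. Since $R(\rho-P\rho)=\rho-h\int\rho$, (H5) gives the first cohomological equation:
$$
\Lambda(\rho-P\rho)=\mathsf b(\rho). \tag{6}
$$

For $f:\mathbb R^d\to\mathbb R$ with $\nabla f\in C_b^2$, let $\Xi=\nabla f(x)\cdot\Lambda$ and
$$
\begin{aligned}
\mathcal D(\rho)=\sum_i\Big\{&\nabla f\cdot\int(\dot B_iP_i\rho+B_i\dot P_i\rho)+\tfrac12\nabla^2f:\int B_i\otimes B_i\,P_i\rho\\
&+\Xi(\dot P_i\rho)+(\partial_\alpha\Xi)(B_i^\alpha P_i\rho)\Big\}.
\end{aligned}\tag{7}
$$
The series converges by (H4). Define $\mathcal Af=\mathcal D(h)/\bar\tau$. Then $\mathcal A=\bar a\cdot\nabla+\frac12\Sigma:\nabla^2$, where
$$
\bar\tau\bar a=\sum_i\Big\{\int(\dot B_iP_ih+B_i\dot P_ih)+\Lambda(\dot P_ih)+(\partial_\alpha\Lambda)(B_i^\alpha P_ih)\Big\}, \tag{8}
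$$
$$
\bar\tau\Sigma^{\alpha\beta}=\int B^\alpha B^\beta h+\Lambda^\beta(P(B^\alpha h))+\Lambda^\alpha(P(B^\beta h)). \tag{9}
$$
By (5) and Lemma 3, both coefficients lie in $C_b^6$. The right side of (9) is the Green–Kubo formula for the limiting covariance of $n^{-1/2}\sum_{j<n}B\circ F_x^j$. Thus $\Sigma\ge0$.

Finally, let $\Theta=(\mathcal D-\mathcal Af(x)\,\mathsf t)\circ R$. This solves the second cohomological equation:
$$
\Theta(\rho-P\rho)=\mathcal D(\rho)-\mathcal Af(x)\,\mathsf t(\rho). \tag{10}
$$
Lemma 3 gives
$$
\begin{aligned}
|\partial_x^j\Xi(\rho)|&\le C\|\nabla f\|_{C^j}\|\rho\|_{j+1}&&(j\le2),\\
|\partial_x^j\Theta(\rho)|&\le C\|\nabla f\|_{C^{j+1}}\|\rho\|_{j+2}&&(j\le1).
\end{aligned}\tag{11}
$$

## 4. One excursion of the coupled system

A *standard pair* $\omega=(x,g,\rho)$ consists of a smooth graph $G=x+\varepsilon g$ over $Y$, with $g(0)=0$, and a smooth positive probability density $\rho$, such that
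$$
|D^kg|\le K_k\quad(1\le k\le4),\qquad |D^k\log\rho|\le K_k\quad(1\le k\le3).
$$
It represents the law of $(G(y),y)$ when $y$ has density $\rho$. We call $x$ its *base point*.

The constants $K_k$ and a small $\delta>0$ are chosen in Lemma 4. Assume $\varepsilon\le\delta$ and put $I_\varepsilon=\{i:\varepsilon\sigma_i\le\delta\}$. For $i\in I_\varepsilon$, the contraction principle gives a unique solution $\phi_i(z)$ of
$$
\phi_i=\psi_i(\varepsilon,x+\varepsilon g(\phi_i),z). \tag{12}
$$
Set
$$
\hat B_i=B_i(\varepsilon,G\circ\phi_i,\cdot),\qquad \hat g_i=g\circ\phi_i+\hat B_i,\qquad G_i=x+\varepsilon\hat g_i,
$$
$$
\eta_i=(\rho\circ\phi_i)\,|\det D\phi_i|=\frac{(\rho\circ\phi_i)\,J_i(\varepsilon,G\circ\phi_i,\cdot)}{\det\big(\mathrm{Id}-\varepsilon D_x\psi_i(\varepsilon,G\circ\phi_i,\cdot)\,Dg\circ\phi_i\big)}. \tag{13}
$$
Let $p_i=\int\eta_i$, $c_i=\hat g_i(0)$, and
$$\omega_i=(x+\varepsilon c_i,\ \hat g_i-c_i,\ \eta_i/p_i).$$

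By (H1), the maps $\phi_i$ are injective on $\operatorname{int}Y$ and the sets $\phi_i(\operatorname{int}Y)$ are disjoint. The event $y\in\phi_i(\operatorname{int}Y)$ has probability $p_i$. Conditionally on it, the state after $\tau_i$ steps has law $\omega_i$.

We assign the remaining probability $p_\dagger$ to an extra symbol $\dagger$, and set $\omega_\dagger=\omega$ and $\tau_\dagger=\sigma_\dagger=1$.

**Lemma 4.** *One can choose the $K_k$ arbitrarily large, and then $\delta$ small, so that every $\omega_i$ is standard. Moreover,*
$$
p_i\le Cw_i,\qquad |c_i|\le C\sigma_i,\qquad p_\dagger\le C\varepsilon^2\kappa. \tag{14}
$$

*Proof.* In this proof $C_K$ may depend on the $K_k$. Until they are chosen, $C$ does not.

Implicit differentiation of (12) gives $\|\phi_i\|_4\le C_K$. The mean value formula in the slow variable and (H2) then give
$$
\|\phi_i-\psi_i(\varepsilon,x,\cdot)\|_4+\|\hat B_i-B_i(\varepsilon,x,\cdot)\|_4+\big\|\log|\det D\phi_i|-\log J_i(\varepsilon,x,\cdot)\big\|_3\le C_K\varepsilon\sigma_i .
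$$
The right side is at most $C_K\delta$. For small $\delta$ we therefore have $|D\phi_i|\le\lambda'=(1+\lambda)/2$ and $\|\phi_i\|_4\le C$. The relevant derivatives of positive order of $\hat B_i$ and $\log|\det D\phi_i|$ are also at most $C$.

By the chain rule, $|D^k\hat g_i|$ and $|D^k\log\eta_i|$ are at most
$$\lambda'K_k+C(1+K_1+\dots+K_{k-1}).$$
Choose $K_1,\dots,K_4$ successively so that this is at most $K_k$. Then choose $\delta$.

The first two bounds in (14) follow from (H2). For the last, note that $y\in\phi_i(Y)$ if and only if $y\in\psi_i(\varepsilon,G(y),Y)$. So (H3) gives $p_\dagger\le C\sum_{\varepsilon\sigma_i>\delta}w_i\le C\varepsilon^2\kappa$. ∎

Define the corrected test function
$$
V^f(\omega)=\int f(G)\rho+Z(x,g,\rho),\qquad
Z(x,g,\rho)=\varepsilon\,\Xi(\rho)+\varepsilon^2(\partial_\alpha\Xi)(g^\alpha\rho)+\varepsilon^2\Theta(\rho),
$$
where the functionals are evaluated at $x$. It is linear in $f$, and by (11),
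$$
|V^f(\omega)-f(x)|\le C\varepsilon\|\nabla f\|_{C^1}. \tag{15}
$$

The next estimate is the core of the proof.

**Proposition 5.** *For every standard pair $\omega$ with base point $x$,*
$$
\Big|\sum_{i\in I_\varepsilon\cup\{\dagger\}}p_i\big(V^f(\omega_i)-V^f(\omega)-\varepsilon^2\tau_i\,\mathcal Af(x)\big)\Big|\le C\varepsilon^2\kappa\,\|\nabla f\|_{C^2}.
$$

*Proof.* We may assume $\|\nabla f\|_{C^2}\le1$ and $f(x)=0$. Fix $i\in I_\varepsilon$.

*Step 1: expansion of a branch.* Keep $x,g,\rho$ fixed, and regard $\varepsilon$ in (12) and (13) as a variable in $[0,\delta/\sigma_i]$. As functions of $(\varepsilon\sigma_i,x,z)$, the maps $\psi_i$, $B_i/\sigma_i$ and $J_i/w_i$ are bounded in $C^{10}$. Implicit differentiation therefore gives, for $k+l\le3$,
$$
\|\partial_\varepsilon^l\phi_i\|_k\le C\sigma_i^l,\qquad \|\partial_\varepsilon^l\hat B_i\|_k\le C\sigma_i^{l+1},\qquad \|\partial_\varepsilon^l\eta_i\|_k\le Cw_i\sigma_i^l. \tag{16}
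$$
At $\varepsilon=0$ we have $\phi_i=\psi_i$, $\hat B_i=B_i$, $\eta_i=P_i\rho$, and
$$
\begin{gathered}
\partial_\varepsilon\phi_i=\dot\psi_i+(g^\alpha\circ\psi_i)\,\partial_\alpha\psi_i,\qquad
\partial_\varepsilon\hat B_i=\dot B_i+(g^\alpha\circ\psi_i)\,\partial_\alpha B_i,\\
\partial_\varepsilon\eta_i=\dot P_i\rho+(\partial_\alpha P_i)(g^\alpha\rho).
\end{gathered}\tag{17}
$$
In the last formula, the term containing $Dg$ comes from the denominator in (13).

*Step 2: change of base point.* Differentiate $Z(x+s\varepsilon c_i,\ \hat g_i-sc_i,\ \eta_i)$ in $s\in[0,1]$. The two terms $\pm\varepsilon^2c_i^\alpha(\partial_\alpha\Xi)(\eta_i)$ cancel. What remains is
$$
\varepsilon^3c_i^\beta\big[(\partial_\beta\partial_\alpha\Xi)\big((\hat g_i^\alpha-sc_i^\alpha)\eta_i\big)+(\partial_\beta\Theta)(\eta_i)\big].
$$
This is $O(\varepsilon^3w_i\sigma_i^2)$ by (11) and (16). Hence
$$
p_iV^f(\omega_i)=\int f(G_i)\eta_i+Z(x,\hat g_i,\eta_i)+O(\varepsilon^3w_i\sigma_i^2).
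$$

*Step 3: Taylor expansion.* Expand $\eta_i$ to first order in $C^1$. Expand $\eta_i$ and $\hat g_i\eta_i$ to order zero in $C^2$. By (11), (16) and (17),
$$
\begin{aligned}
Z(x,\hat g_i,\eta_i)={}&\varepsilon\,\Xi(P_i\rho)+\varepsilon^2\big(\partial_\alpha(\Xi\circ P_i)\big)(g^\alpha\rho)\\
&+\varepsilon^2\big[\Xi(\dot P_i\rho)+(\partial_\alpha\Xi)(B_i^\alpha P_i\rho)+\Theta(P_i\rho)\big]+O(\varepsilon^3w_i\sigma_i^2).
\end{aligned}
$$
With derivatives of $f$ taken at $x$, we also have
$$
f(G_i)-f(G\circ\phi_i)=\varepsilon\nabla f\cdot\hat B_i+\varepsilon^2\nabla^2f:\big((g\circ\phi_i+\tfrac12\hat B_i)\otimes\hat B_i\big)+O(\varepsilon^3\sigma_i^3).
$$
Write $\mathsf b_i(\rho)=\int B_iP_i\rho$. Multiplying by $\eta_i$ and using (16) and (17) gives
$$
\begin{aligned}
\int f(G_i)\eta_i={}&\int_{\phi_i(Y)}f(G)\rho+\varepsilon\nabla f\cdot\mathsf b_i(\rho)+\varepsilon^2\big(\partial_\alpha(\nabla f\cdot\mathsf b_i)\big)(g^\alpha\rho)\\
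&+\varepsilon^2\Big[\nabla f\cdot\int(\dot B_iP_i\rho+B_i\dot P_i\rho)+\tfrac12\nabla^2f:\int B_i\otimes B_i\,P_i\rho\Big]+O(\varepsilon^3w_i\sigma_i^3).
\end{aligned}
$$

*Step 4: summation.* The remainders sum over $I_\varepsilon$ to $O(\varepsilon^2\kappa)$. The integrals over $\phi_i(Y)$ sum to $\int f(G)\rho+O(p_\dagger)$. The symbol $\dagger$ contributes $O(p_\dagger)$.

The other terms are $O(w_i(\varepsilon\sigma_i+\varepsilon^2\sigma_i^2))$, so extending their sums to all of $I$ costs $O(\varepsilon^2\kappa)$. With $E=\nabla f\cdot\mathsf b+\Xi\circ P-\Xi$, we obtain
$$
\sum_ip_iV^f(\omega_i)-V^f(\omega)=\varepsilon E(\rho)+\varepsilon^2(\partial_\alpha E)(g^\alpha\rho)+\varepsilon^2\big[\mathcal D(\rho)-\Theta(\rho-P\rho)\big]+O(\varepsilon^2\kappa).
$$
By (6), $E$ vanishes for every $x$, so $\partial_\alpha E$ vanishes too. This removes the dependence on $g$. By (10), the bracket equals $\mathcal Af(x)\,\mathsf t(\rho)$. Finally, (14) and (16) give $\mathsf t(\rho)=\sum_ip_i\tau_i+O(\varepsilon)$. ∎

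## 5. Proof of Theorem 2

Smooth positive densities are dense among probability densities in $L^1$. So it suffices to treat such $\rho_0$. Choose the $K_k$ so that $\Omega_0=(\xi,0,\rho_0)$ is standard.

Let $(\Omega_k)$ be the Markov chain that moves from $\omega$ to $\omega_i$ with probability $p_i$. Let $i_k$ be the $k$th symbol, $\mathcal F_k$ the filtration of the symbols, and $X_k$ the base point of $\Omega_k$. Put $t_k=\tau_{i_1}+\dots+\tau_{i_k}$.

Until the first $\dagger$, we read the symbols from the orbit of (1). Afterwards we use independent randomness. By (14), a $\dagger$ occurs in the first $2\varepsilon^{-2}$ steps with probability $O(\kappa)$. Outside that event, boundedness of $a$ and $b$ gives
$$
|x_j-X_k|\le C\varepsilon(1+|j-t_k|)\qquad(j\ge0,\ k\le2\varepsilon^{-2}). \tag{18}
$$

Let $M_\varepsilon=\max_{k\le2\varepsilon^{-2}}\varepsilon\sigma_{i_k}$. For $s>\varepsilon$,
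$$\mathbb EM_\varepsilon^2\le s^2+C\sum_{\varepsilon\sigma_i>s}w_i\sigma_i^2 .$$
Thus $M_\varepsilon\to0$ in $L^2$.

**Tightness.** Let $V_k\in\mathbb R^d$ have components $V^f(\Omega_k)$, where $f$ runs over the coordinate functions. Then $V_k=X_k+O(\varepsilon)$. By Proposition 5 and (14), the increments of $V_k$ have conditional mean and conditional second moment $O(\varepsilon^2)$. So for every bounded stopping time $\nu$,
$$\mathbb E|V_{\nu+n}-V_\nu|^2\le C(\varepsilon^2n+\varepsilon^4n^2).$$
By Aldous's criterion, the processes $s\mapsto X_{\lfloor s/\varepsilon^2\rfloor}$, $s\le2$, are tight. Their limits are continuous because $M_\varepsilon\to0$.

Let $k(t)=\min\{k:\varepsilon^2t_k>t\}$ and $\tilde X(t)=X_{k(t)}$. Each $k(t)$ is a bounded stopping time, and
$$0\le k(t')-k(t)\le\varepsilon^{-2}(t'-t)+1\qquad(t\le t').$$
So $\tilde X$ is also tight, with continuous limits. By (18), $\sup_{t\le1}|\tilde X(t)-x^\varepsilon(t)|\to0$ in probability.

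**The limit.** Let $f\in C_c^\infty$. By Proposition 5, the sequence
$$V^f(\Omega_k)-\varepsilon^2\sum_{l<k}\tau_{i_{l+1}}\mathcal Af(X_l),\qquad k\le2\varepsilon^{-2},$$
is within $O(\kappa)$ of a martingale. Stop it at $k(t)$ and use (15). This shows that
$$f(\tilde X(t))-\int_0^t\mathcal Af(\tilde X(s))\,ds$$
is within $O(\kappa+M_\varepsilon)$ of an $\mathcal F_{k(t)}$-martingale. The process $\tilde X$ is adapted to this filtration, and the error tends to zero in $L^1$. Hence every limit solves the martingale problem for $\mathcal A$ started at $\xi$. Uniqueness gives convergence.

**The rate.** By mollification we may take $f\in C_b^\infty$ with $\|f\|_{C^4}\le1$. Let $u$ be as in (4), and put
$$N=\lfloor t/\varepsilon^2\rfloor,\qquad f_j=u\big(\varepsilon^2(N-j)^+,\cdot\big).$$
For $j<N$, (4) shows that $\Delta=f_{j+\tau_i}-f_j$ satisfies
$$
\|\Delta\|_{C^2}\le C\varepsilon^2\tau_i,\qquad
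\Delta=-\varepsilon^2\tau_i\,\mathcal Af_j+O\big(\varepsilon^4\tau_i^2+\varepsilon^2\tau_i1_{\{\tau_i>N-j\}}\big).
$$
If $\omega$ has base point $x$, then (14) and (15) give $V^\Delta(\omega_i)=\Delta(x)+O(\varepsilon^3\sigma_i^2)$.

Put $\pi(j)=\sum_iw_i\tau_i1_{\{\tau_i>j\}}$. By (H4), $\sum_j\pi(j)<\infty$. Proposition 5 and linearity in $f$ show that, on $\{t_k<N\}$,
$$
\Big|\mathbb E\big[V^{f_{t_{k+1}}}(\Omega_{k+1})-V^{f_{t_k}}(\Omega_k)\,\big|\,\mathcal F_k\big]\Big|\le C\varepsilon^2\big(\kappa+\pi(N-t_k)\big).
$$
Sum up to $\nu=\min\{k:t_k\ge N\}\le N$. The $t_k$ are distinct, so $\sum_{k<\nu}\pi(N-t_k)\le C$. Using (15), we get
$$|\mathbb Ef(X_\nu)-u(\varepsilon^2N,\xi)|\le C\kappa .$$

The overshoot satisfies
$$\mathbb E(t_\nu-N)\le C\,\mathbb E\sum_{k<\nu}\pi(N-t_k)\le C .$$
So (18) gives $|\mathbb Ef(X_\nu)-\mathbb Ef(x_N)|\le C\kappa$. Since $u(\varepsilon^2N,\xi)=u(t,\xi)+O(\varepsilon^2)$, the proof is complete. ∎

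## 6. Verification for intermittent maps

Take $Y=[0,1]$, $I=\{1,2,\dots\}$ and $\tau_n=n$. An excursion of type $n$ is an orbit segment with
$$y_0,\dots,y_{n-2}\le\tfrac12<y_{n-1}.$$
With $L=\log(en)$, put
$$
\sigma_n=nL^{10},\qquad w_n=n^{-1-1/\gamma_+}L^{10}.
$$
Then (H4) holds because $\gamma_+<\frac12$. Moreover,
$$
\kappa(\varepsilon)\le\sum_nn^{1-1/\gamma_+}\log^{40}(en)\min(1,\varepsilon n),
$$
which is bounded as in Theorem 1(b).

The difficulty is that the exponent changes during an excursion. We first treat the successive exponents as independent complex variables.

Let $\ell_\gamma$ be the inverse of the left branch with exponent $\gamma$. Fix $n$ and $\gamma_0\in[\gamma_-,\gamma_+]$, and define
$$
v_1=\frac{1+z}2,\qquad v_{j+1}=\ell_{\gamma_0+\theta_j/L}(v_j)\quad(1\le j<n).
$$

**Lemma 6.** *There is $\delta_1>0$ such that the $v_j$ extend holomorphically to the complex domain $\max_j|\theta_j|<\delta_1$, $\operatorname{dist}(z,[0,1])<\delta_1$, and satisfy there*
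$$
|v_j|\asymp j^{-1/\gamma_0},\qquad|\partial_zv_j|\asymp j^{-1-1/\gamma_0}. \tag{19}
$$
*For $\ell=\ell_{\gamma_0}$, $j\ge0$, $0<y\le1$ and $1\le k\le3$,*
$$
y^{k-1}|(\ell^j)^{(k)}(y)|\le C(1+jy^{\gamma_0})^{-1-1/\gamma_0}. \tag{20}
$$
*All constants are independent of $n$ and $\gamma_0$.*

*Proof.* Use the classical approximate Fatou coordinate $U=(2y)^{-\gamma_0}$. The left branch with exponent $\gamma_0(1+\vartheta)$ becomes
$$S(U)=U(1+U^{-1-\vartheta})^{-\gamma_0}.$$
Fix a large $A$. If $\operatorname{Re}U\ge A$, $|\vartheta|\le1$ and $|U^{-\vartheta}-1|\le\frac18$, then expansion in $U^{-1-\vartheta}$ gives
$$
|S(U)-U+\gamma_0|\le\frac{\gamma_0}4,\qquad |S'(U)-1|\le C\Big(\frac{|\vartheta|}{|U|}+\frac1{|U|^2}\Big)\le\frac12. \tag{21}
$$
Suppose (21) holds on the disc $|U-U'-\gamma_0|\le\gamma_0/2$. Then $U\mapsto U'+U-S(U)$ is a contraction of this disc. Its fixed point extends $S^{-1}(U')$ holomorphically.

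Put $U_j=(2v_j)^{-\gamma_0}$. Choose $j_0$ so that $U_{j_0}>A+1$ for $\theta=0$, all $z\in[0,1]$ and all $\gamma_0$. By analyticity and compactness, (19) holds for $j\le j_0$ when $\delta_1$ is small. We may also arrange that $\operatorname{Re}U_{j_0}>A$ and $|U_{j_0}|\le A'$ for a constant $A'$.

Shrink $\delta_1$ so that $|U^{-\vartheta}-1|\le\frac18$ whenever $\operatorname{Re}U\ge A$, $|U|\le A'+n$ and $|\vartheta|\le\delta_1/(\gamma_0L)$. This is possible uniformly in $n$, because $|\log U|\le CL$. By induction,
$$\operatorname{Re}U_j\ge A+(j-j_0)\gamma_0/2,\qquad |U_j|\le A'+j\qquad(j_0\le j\le n).$$
Along this orbit,
$$\sum_j|S'(U_j)-1|\le C\sum_{j\le n}\Big(\frac1{Lj}+\frac1{j^2}\Big)\le C .$$
Hence $|\partial_zU_j|\asymp1$. Since $v_j=\frac12U_j^{-1/\gamma_0}$, this proves (19).

For $\vartheta=0$ the same argument works on the whole half-plane $\operatorname{Re}U\ge A$. For small $y$, it bounds $|(\ell^j)'|$ on the disc with centre $y$ and radius $y/2$ by
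$$C\,|U/S^{-j}(U)|^{1+1/\gamma_0}\le C(1+jy^{\gamma_0})^{-1-1/\gamma_0}.$$
Cauchy's estimates give (20) for these $y$. All other $y$ become small after a bounded number of iterates of $\ell$. ∎

We now solve for the coupled excursion. Fix $\bar x$, let $\gamma_0=\gamma(\bar x)$, and rescale:
$$
x=\bar x+\zeta/L,\qquad \varepsilon=s/(nL),\qquad x_j=\bar x+u_j/L .
$$
Give $\mathbf u=(u_0,\dots,u_{n-1})$ the maximum norm. Call a function of the rescaled variables and $z$ *tame* if it and each of its derivatives are bounded uniformly in $n$ and $\bar x$.

Given $\mathbf u$ and the endpoint $y_n=z$, the fast orbit is $y_j(\mathbf u,z)=v_{n-j}$, with
$$\theta_{n-1-j}=L\big(\gamma(\bar x+u_j/L)-\gamma_0\big).$$
The map $\mathbf u\mapsto\theta$ acts coordinatewise, so it is tame. It sends a fixed small ball $|\mathbf u|\le c$ into $\max_j|\theta_j|\le\delta_1/2$. Cauchy's estimates for Fréchet derivatives in the maximum norm do not depend on the dimension. Hence, by (19),
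$$
j^{1/\gamma_0}v_j\quad\text{and}\quad j^{1+1/\gamma_0}\partial_zv_j\quad\text{are tame, uniformly in }j. \tag{22}
$$

The slow equations read $\mathbf u=\Phi(\mathbf u,\zeta,s,z)$, where
$$
\Phi_j=\zeta+\frac sn\sum_{l<j}(b+\varepsilon a)\big(\bar x+u_l/L,\ y_l(\mathbf u,z)\big).
$$
The map $\Phi$ is tame. Take $|\zeta|\le c/2$ and $|s|\le\delta_0$, with $\delta_0$ small. Then $\Phi$ is a $\frac12$-contraction of the ball $|\mathbf u|\le c$, and every solution lies in that ball. So there is a unique solution $\mathbf u(\zeta,s,z)$, and it is tame.

We need an extra factor $1/n$ in the $z$-derivative. By (22) and the summability of $j^{-1-1/\gamma_0}$, the partial derivative $\partial_z\Phi$ is $s/n$ times a tame function. Therefore so is
$$\partial_z\mathbf u=(\mathrm{Id}-D_{\mathbf u}\Phi)^{-1}\partial_z\Phi .$$

Along this solution define
$$\psi_n(\varepsilon,x,z)=y_0,\qquad B_n(\varepsilon,x,z)=\sum_{j<n}(b+\varepsilon a)(x_j,y_j).$$
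By uniqueness these do not depend on $\bar x$. They are defined whenever $\varepsilon\sigma_n\le\delta_0$. The preceding estimates give three facts.

- The functions $n^{1/\gamma_0}\psi_n$ and $B_n/n$ are tame.
- The function $\partial_zB_n$ is tame. Indeed, its $j$th summand is $O\big(n^{-1}+(n-j)^{-1-1/\gamma_0}\big)$, and so is each derivative of that summand.
- We have $\partial_z\psi_n=\partial_zv_n+D_{\mathbf u}v_n\,\partial_z\mathbf u=\partial_zv_n\,(1+s\cdot\text{tame})$.

For small $\delta_0$, the last fact shows that $n^{1+1/\gamma_0}J_n$ is tame and bounded below. It also gives $0<\partial_z\psi_n\le\frac34$, since $0<\partial_zv_n\le\frac12$. Now $\partial_x=L\partial_\zeta$ and $\partial_\varepsilon=nL\partial_s$, while $z$ is not rescaled. All the bounds in (H2) follow.

Hypothesis (H1) holds by construction, since the forward orbit determines $(n,z)$.

Uniqueness also gives $\psi_{n+1}(\varepsilon,x,1)=\psi_n(\varepsilon,x,0)$, because both correspond to $y_{n-1}=\frac12$. Also $\psi_1(\varepsilon,x,1)=1$. So for every $x$ the first $N$ branches cover
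$$[\psi_N(\varepsilon,x,0),1]\supset[CN^{-1/\gamma_+},1].$$
This gives (H3).

Finally, with $\ell=\ell_{\gamma(x)}$, the usual inducing formula is
$$
\bar\tau\,\frac{d\mu_x}{dy}=\sum_{j\ge0}(h\circ\ell^j)(\ell^j)'. \tag{23}
$$
Thus $\int Bh=\bar\tau\int b\,d\mu_x=0$, which is (H5).

Theorem 2 now proves parts (a) and (b) of Theorem 1, except for the claims about $Q$ and formula (3).

**Remark.** These estimates and Lemma 3 hold to every order, with higher powers of $L$, and they do not use (H5). So for every $b_0\in C_b^\infty$, the centered function $b=b_0-\int b_0\,d\mu_x$ satisfies the assumptions of Theorem 1.

## 7. Identification of the coefficients

For functions on $(0,1]$ put
$$\|q\|_*=\max_{0\le k\le2}\ \sup_y\ y^{k+1/2}|q^{(k)}(y)| .$$
By Section 6, $\psi_n\asymp n^{-1/\gamma(x)}$ and $|D^k\psi_n|\le CL^k\psi_n$. Hence
$$
|D^k(P_nq)|\le Cn^{-1-1/(2\gamma_+)}L^k\|q\|_*\qquad(k\le2), \tag{24}
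$$
where $D$ acts in $(x,z)$. Since $1/(2\gamma_+)>1$, the functional
$$\Gamma(q)=\mathsf b(q)+\Lambda(Pq)$$
is defined when $\|q\|_*<\infty$, and it can be differentiated in $x$ term by term. Both $\Gamma(q)$ and $(\partial_\alpha\Gamma)(q)$ are $O(\|q\|_*)$. By (6), $\Gamma=\Lambda$ on $C^2[0,1]$.

**Lemma 7.** *If $\|q\|_*<\infty$ and $\int q=0$, then*
$$\mathcal U_r(q):=\sum_{n\ge0}r^n\int b(x,T_x^ny)\,q(y)\,dy\ \longrightarrow\ \Gamma(q)\qquad\text{as }r\uparrow1 .$$

*Proof.* The functionals $(1-r)\mathcal U_r$ are uniformly bounded on $L^1$. They tend to zero pointwise, by the ergodic theorem and the centering of $b$.

Suppose $\tau\tilde q\in L^1$. Splitting the sum at time $\tau$ gives
$$
\mathcal U_r(\tilde q-P\tilde q)=\int\sum_{j<\tau}r^j(b\circ T_x^j)\,\tilde q\ -\ (1-r)\,\mathcal U_r\Big(P\Big(\frac{1-r^\tau}{1-r}\,\tilde q\Big)\Big).
$$
The argument of the last functional converges in $L^1$ to $P(\tau\tilde q)$. So the right side tends to $\mathsf b(\tilde q)$.

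Now take $\tilde q=q+RPq$. Then $\tau\tilde q\in L^1$ by (24), $\tilde q-P\tilde q=q$, and $\mathsf b(\tilde q)=\Gamma(q)$. ∎

Fix $x$, write $\gamma=\gamma(x)$, and suppress $x$ in $a$ and $b$. Define
$$
q_0^\alpha(z)=b^\alpha\big(\tfrac{1+z}2\big)h(z),\qquad q_j^\alpha=(b^\alpha\circ\ell)(h\circ\ell^j)(\ell^j)'\quad(j\ge1),\qquad q^\alpha=\sum_{j\ge0}q_j^\alpha .
$$
By (20), $\|q_j^\alpha\|_*\le Cj^{-1/(2\gamma)}$ for $j\ge1$, which is summable. By (23), $q^\alpha$ is the density of $\bar\tau\,(T_x)_*(b^\alpha\mu_x)$. In particular it has mean zero. Lemma 7, applied at $x'$, gives
$$
\bar\tau(x)\,Q^{\alpha\beta}(x,x')=\Gamma^\beta_{x'}(q^\alpha). \tag{25}
$$
So $Q$ exists and is differentiable in $x'$.

**The covariance.** Splitting $B_n$ into its summands gives
$$
B_n^\alpha P_nh=\sum_{j=1}^{n-1}P_{n-j}q_j^\alpha+b^\alpha\big(\tfrac{1+z}2\big)P_nh. \tag{26}
$$
Hence $P(B^\alpha h)=q_0^\alpha+\sum_{j\ge1}Pq_j^\alpha$, and
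$$
\Gamma^\beta(q^\alpha)=\Lambda^\beta(P(B^\alpha h))+\int\sum_{0\le l<l'<\tau}(b^\alpha\circ T_x^l)(b^\beta\circ T_x^{l'})\,h .
$$
Expanding $B^\alpha B^\beta$ in (9) now gives the formula for $\Sigma$ in (3).

**The drift.** Let $\varphi\in C_c^\infty(0,1)$. Integrate the two functions
$$\varphi(y_n)\qquad\text{and}\qquad\varphi(y_n)\sum_{l<n}(b+\varepsilon a)(x_l,y_l)$$
against $h(y_0)\,dy_0$ over excursions of type $n$. Differentiate at $\varepsilon=0$ with $y_0$ fixed. There are no boundary terms, because $\varphi$ has compact support.

We have $\dot x_l=\sum_{j=1}^lb(y_{j-1})$. So the chain rule gives one term for each $j$, in which $x_j,\dots,x_{n-1}$ move together in the direction $b(y_{j-1})$. Put
$$s_j=\sum_{l=1}^jb\circ\ell^l,\qquad A_n=\sum_{l<n}a\circ T_x^l\circ\psi_n .$$
Changing variables to $y_j$ in the $j$th term, we obtain
$$
\dot P_nh=\sum_{j=1}^{n-1}(\partial_\alpha P_{n-j})q_j^\alpha,
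$$
$$
\dot B_nP_nh+B_n\dot P_nh=A_nP_nh+\sum_{j=1}^{n-1}\Big[\big(\partial_\alpha(B_{n-j}P_{n-j})\big)q_j^\alpha+(\partial_\alpha P_{n-j})(s_jq_j^\alpha)\Big].
$$

The terms containing $s_j$ contribute nothing to (8). To see this, let $e_k=\psi_k(0,x,0)$, so that $\sum_{n\le k}\int P_nq=\int_{e_k}^1q$. The integrals of those terms, summed over $n\le N$, equal
$$-\sum_{j=1}^{N-1}(s_jq_j^\alpha)(e_{N-j})\,\partial_\alpha e_{N-j}.$$
By (20) and the bounds on $\psi_k$, this is at most a constant times
$$
\sum_{j=1}^{N-1}j\Big(\frac{N-j}N\Big)^{1+1/\gamma}(N-j)^{-1/\gamma}\log(eN)\le N^{2-1/\gamma}\log(eN)\longrightarrow0 .
$$

The other double series converge absolutely, by (24) and the bound on $\|q_j^\alpha\|_*$. Substituting them and (26) into (8) gives
$$
\bar\tau\bar a=\bar\tau\int a\,d\mu_x+\sum_{j\ge1}(\partial_\alpha\Gamma)(q_j^\alpha)+(\partial_\alpha\Lambda)(q_0^\alpha)=\bar\tau\int a\,d\mu_x+(\partial_\alpha\Gamma)(q^\alpha).
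$$
By (25) this is the drift in (3). Parts (a) and (b) of Theorem 1 are proved.

## 8. Lower bounds

Take $\gamma$ constant, $d=1$, $a=0$, $\xi=0$, $\rho_0=1$ and $b=b(y)$. Put $N=\lfloor\varepsilon^{-2}\rfloor$ and $S_j=\sum_{l<j}b\circ T^l$. Then $x_N=\varepsilon S_N$.

**The bound $c\varepsilon$.** Choose $\varphi\in C_c^\infty(0,1)$ with $\int\varphi\,d\mu\ne\int\varphi\,dy$, and let $b=\varphi\circ T-\varphi$. Then $b$ is smooth and $X\equiv0$. Since $T$ is mixing,
$$\varepsilon^{-1}\,\mathbb E\sin x_N\to\int\varphi\,d\mu-\int\varphi\,dy\ne0 .$$
So $\mathcal E(\varepsilon)\ge c\varepsilon$.

**The second bound.** Take a smooth centered $b$ with $b(0)=1$. By (19), $B_n=n+O(1)$. We show that a single excursion of length about $H=\varepsilon^{-1}|\log\varepsilon|$ produces the required error.

Let $t_k$ now denote the successive return times of the orbit. By (H2), conditionally on the types of the first $k$ excursions, the density of $y_{t_k}$ lies between two positive constants, and $S_{t_k}$ is determined up to $O(1)$. By [15, Theorem 2.4],
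$$\big\|\max_{j\le N}|S_j|\big\|_{L^2(\mu)}\le C\sqrt N .$$
The same bound holds for Lebesgue measure, since $d\mu/dy$ is bounded below.

Let $E_k$ be the union of those cylinders of the first $k$ excursions for which:

- $t_k\le N/2$;
- all $k$ excursions have length at most $H$;
- $|S_{t_k}|\le K\sqrt N$ at some point of the cylinder.

The first condition fails with probability $O(k/N)$, the second with probability $O(kH^{-1/\gamma})$. The probability that the first holds and the third fails is $O(K^{-2})$. So for large $K$, small $c_1$ and small $\varepsilon$, we have $\mathbb P(E_k)\ge\frac12$ for all $k\le c_1N$.

Let $E_k'\subset E_k$ be the event that, in addition, the next excursion has length in $(H,2H]$ and $|S_N-S_{t_{k+1}}|\le K\sqrt N$. The conditional density bounds, (19) and the maximal inequality give $\mathbb P(E_k')\ge cH^{-1/\gamma}$.

The events $E_k'$ are disjoint, and $x_N\ge\frac12|\log\varepsilon|$ on each of them. Therefore
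$$
\mathbb P\big(x_N\ge\tfrac12|\log\varepsilon|\big)\ge cNH^{-1/\gamma}\ge c'\varepsilon^{1/\gamma-2}|\log\varepsilon|^{-1/\gamma}.
$$

Let $f$ be a translate of a fixed smooth function, increasing from $0$ to $1$ on $[\frac12|\log\varepsilon|-1,\ \frac12|\log\varepsilon|]$. Since $X(1)$ is Gaussian, $\mathbb Ef(X(1))$ is smaller than every power of $\varepsilon$. This proves Theorem 1(c). ∎
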